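\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}

\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\End}{\on{End}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Pic}{\on{Pic}}
\newcommand{\wt}{\on{wt}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\bF}{\mathbb F}
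\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\vp}{\varpi}

\begin{document}

\title{Compactness of Hecke operators for curves with good reduction over non-Archimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the compactness conjecture of Etingof-Frenkel-Kazhdan for vector bundles of any rank on a curve of genus at least $2$ with good reduction over a non-Archimedean local field. We also show that Schwartz half-densities on the moduli space are square integrable and Hecke finite. One step is a function-theoretic analogue of Raskin's descent along the congruence subgroups of a loop group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

The analytic Langlands correspondence studies bundles on a curve over a local field by means of Hecke operators on a Hilbert space. In the non-Archimedean case these operators go back to Braverman-Kazhdan \cite{bk1} and Kontsevich \cite{kon}. The general program was formulated by Etingof-Frenkel-Kazhdan \cite{efk1}, and is surveyed in \cite{bk2}.

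The spectral theory rests on a conjecture: the Hecke operators, which are singular integrals over subvarieties of the moduli space, are compact. In this paper we prove this for vector bundles on curves with good reduction.

\subsection{Notation}\label{ss:notation}

Let $F$ be a non-Archimedean local field with ring of integers $O$, uniformizer $\vp$ and residue field $\bF_q$. We put $O_n=O/\vp^n$. There is no restriction on $q$ or on the characteristic of $F$.

Let $X$ be a smooth projective curve over $O$ with geometrically connected fibers of genus $g\geq 2$. We write $X_F$ for the generic fiber and $X_n$ for the reduction modulo $\vp^n$. For a vector bundle $V$ on $X$ we use $V_F$ and $V_n$ in the same way, and put $\bar V=V_1$. Note that $X(F)=X(O)$ and $\Pic(X_F)=\Pic(X)$.

Fix $r\geq 2$ and a line bundle $L$ on $X$. Let $\cM_L$ be the set of isomorphism classes of geometrically stable bundles of rank $r$ on $X_F$ with determinant isomorphic to $L_F$. It is an $F$-analytic manifold of dimension $D=(r^2-1)(g-1)$. Let $\cH_L$ be the Hilbert space of square integrable half-densities on $\cM_L$.

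\subsection{The compactness conjecture}

Let $x\in X(F)$ and $0<i<r$. A quotient of rank $i$ of the fiber at $x$ defines a modification of a bundle. By an observation of Beilinson-Drinfeld \cite{bd}, a half-density can be integrated canonically over the Grassmannian of these modifications. This defines the Hecke operator $H_{x,i}$, which takes half-densities on $\cM_{L(-ix)}$ to half-densities on $\cM_L$ whenever the integral converges. We recall the construction in \S\ref{ss:hecke}.

\begin{conjecture}[Etingof-Frenkel-Kazhdan, \cite{efk1} Conjecture 1.2]\label{conj:efk}
The operator $H_{x,i}$ extends to a compact operator $\cH_{L(-ix)}\to\cH_L$.
\end{conjecture}

\subsection{Schwartz half-densities}

Let $\cS_n$ be the space of finitely supported functions on the set of isomorphism classes of rank $r$ bundles on $X_n$ with determinant $L_n$. Braverman and Kazhdan \cite{bk2} attach to $f\in\cS_n$ a half-density $Ef$ on $\cM_L$. Its value at a bundle is a weighted sum of $f$ over the integral models of that bundle (see \S\ref{ss:E}). We call these half-densities \emph{Schwartz}. The sum defining $Ef$ is infinite in general, and $Ef$ need not be bounded.

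\begin{conjecture}[Braverman-Kazhdan \cite{bk2}, see also \cite{efk1}]\label{conj:bk}
Schwartz half-densities are square integrable.
\end{conjecture}

\subsection{}

Our result is the following.

\begin{mainthm}[Thm. \ref{t:main}]
Conjectures \ref{conj:efk} and \ref{conj:bk} hold in the setting of \S\ref{ss:notation}. The spaces $E(\cS_n)$ are finite-dimensional, they are preserved by the Hecke operators, and their union is dense. The $j$th singular value of $H_{x,i}$ is $O(j^{-\gamma})$ for some $\gamma>0$.
\end{mainthm}

To obtain operators on a single space one passes to $PGL_r$. Let $\cH^{ad}$ be the space of square integrable half-densities on stable bundles of rank $r$ modulo twisting by line bundles.

\begin{cor}\label{c:pgl}
Suppose the characteristic of $F$ does not divide $r$. Then the $H_{x,i}$ are commuting compact normal operators on $\cH^{ad}$. This space has an orthonormal basis of joint eigenfunctions, each of which is Schwartz. All the eigenvalues are algebraic numbers.
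\end{cor}

\begin{rem}
The conjecture of \cite{efk1} is stated for all reductive groups, curves and local fields. We do not treat bad reduction, Archimedean fields, groups of other types, or $PGL_r$-bundles that do not come from vector bundles. The conjecture also predicts that the common kernel of the Hecke operators is zero, and we do not address that assertion.
\end{rem}

\subsection{Previously known results}

Compactness was proved in \cite{efk2} for $PGL_2$-bundles on $\mathbb P^1$ with parabolic structures, over any local field. The case of four points goes back to \cite{kon}. Square integrability of Schwartz half-densities in the same genus $0$ setting is due to Kazhdan-Polishchuk \cite{kp}.

In higher genus, the spaces $\cS_n$ and their Hecke operators are studied in \cite{bk2}, \cite{bkp1} and \cite{bkpw}. For rank $2$, Braverman-Kazhdan-Polishchuk \cite{bkp2} showed that Schwartz half-densities define smooth functions on the very stable locus, and that they all come from one open substack of finite type. As far as we know, neither conjecture, nor even the boundedness of $H_{x,i}$, had been established for a curve of genus $g\geq 2$.

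\subsection{Methods}

Our splitting by level is suggested by Raskin's proof \cite{ras} of affine Beilinson-Bernstein localization for $GL_2$. He verifies properties of categorical representations of $PGL_2((t))$ by \emph{descent} on the level of a congruence subgroup (\cite{ras} \S5). The Fourier transform along the last congruence quotient splits level $n$ into two parts. The zero frequency comes from level $n-1$. The non-zero frequencies are controlled by \emph{inflation} (\cite{ras} \S3): a non-degeneracy condition on the last layer propagates, by passage to jets, to the abelian quotient of half the depth, and from there to the whole group. Level $1$ is treated separately.

We make a similar splitting with $\vp$ as the loop variable and with $\cS_n$ in the role of the invariants of level $n$. In \cite{ras} the non-zero frequencies have to be detected by a Whittaker model. They must then be regular, which confines the descent to rank one. Here they only have to be contracted by Hecke operators. For this it is enough that they are non-zero, so the argument works in every rank. Our contraction estimate resembles inflation in passing to half the depth, so we use that term from \cite{ras}, but none of its theorems.

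\subsection{Sketch of the proof}

Write $f\in\cS_n$ as the sum of a function of level $n-1$ and a \emph{new} function, which has only non-zero frequencies. The contraction estimate shows that a fixed power of the Hecke operator shrinks new functions by a factor $q^{-\delta n}$, provided they are supported on a fixed finite set of reductions $\bar V$.

To arrange this proviso we move $f$ along Langton's elementary modifications \cite{lan}. This does not change $Ef$. When $\bar V$ is very unstable, it does not raise the level either. Thus $E(\cS_n)$ is finite-dimensional, and the Hecke operator is exponentially small on $E(\cS_n)/E(\cS_{n-1})$.

It remains to prove square integrability, which is a question about level $1$. Two models of one bundle are joined by a path of elementary modifications. All but boundedly many steps of the path require a certain extension to split, and each such step costs a factor of at most $q^{1-g}$. This is a geometric form of the Gindikin-Karpelevich computation.

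\subsection{Structure of this paper}

In \S\ref{s:prelim} we fix measures and define $E$. In \S\ref{s:inflation} we prove the local estimate. In \S\ref{s:main} we state three lemmas and deduce the main theorem from them by descent. The lemmas are proved in \S\ref{s:new}--\ref{s:L2}.

\section{Preliminary material}\label{s:prelim}

\subsection{}

Constants $C$ and $\delta$ are positive and may change from line to line. They never depend on the level $n$ or on the function being estimated.

We write $\mu_{\max}$ and $\mu_{\min}$ for the extreme Harder-Narasimhan slopes of a bundle on $X_1$. There are only finitely many bundles on $X_1$ of given rank and degree with $\mu_{\max}\leq B$. A given bundle has only finitely many subbundles of given rank and degree.

\subsection{Measures}

Let $\Bun_n$ be the set of isomorphism classes of rank $r$ bundles on $X_n$ with determinant isomorphic to $L_n$. Let $\Bun=\varprojlim\Bun_n$ be the analogous set for $X$. We regard $\cS_n$ as a space of functions on $\Bun$. We give $\Bun$ the measure $m$ for which the fiber over $V_n\in\Bun_n$ has volume
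\begin{equation}\label{eq:mass}
q^{-nD}\,|O_n^\times|\,/\,|\Aut V_n|.
\end{equation}
Norms $\|\cdot\|_p$ refer to $m$. We let $\Bun^{\leq B}$ be the compact open subset where $\mu_{\max}(\bar V)\leq B$, and $\Bun^s$ the subset where $V_F$ is geometrically stable. There is a map $\pi:\Bun^s\to\cM_L$, $V\mapsto V_F$.

A \emph{model} of a bundle on $X_F$ is an extension of it to a vector bundle on $X$. Since $X$ is a regular surface, models correspond bijectively to lattices at the generic point of $X_1$. Since $X_1$ is a principal divisor, all models have the same determinant up to isomorphism. So $\pi$ is surjective, and its fibers are the sets of models up to scaling by $F^\times$.

For $V\in\Bun^s$, the $O$-module
\begin{equation}\label{eq:det}
\det R\Gamma(X,\sEnd V)\otimes\det R\Gamma(X,\cO)^{-1}
\end{equation}
is a lattice in the canonical line of $\cM_L$ at $V_F$. Let $\omega_V$ be the absolute value of a generator. It is a density at the point $V_F$.

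\begin{lem}\label{l:measure}
The set $\Bun^s$ is open and has full measure, and $\pi$ is a local homeomorphism. For measurable $f\geq0$ we have
\[
\int_{\Bun}f\,dm=\int_{\cM_L}\ \sum_{V\text{ in the fiber of }\pi}f(V)\,\omega_V .
\]
\end{lem}

\begin{proof}
We may restrict to finitely many reductions $\bar V$. Let $Y$ be the usual locally closed subscheme of a Quot scheme. It classifies bundles with determinant $L$ together with a basis, up to scalars, of the sections of a fixed sufficiently ample twist. It is smooth over $O$, and $\mathsf P=PGL_N$ acts on it with $\dim Y_F-\dim\mathsf P_F=D$.

The relevant parts of $\Bun$ and $\Bun_n$ are $Y(O)/\mathsf P(O)$ and $Y(O_n)/\mathsf P(O_n)$. The stabilizer of $V_n$ is $\Aut(V_n)/O_n^\times$. Counting points shows that \eqref{eq:mass} is the image of the Weil measure on $Y(O)$, divided by the volume of $\mathsf P(O)$. In particular $m$ is well defined.

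The stable locus $Y^s\subset Y_F$ is open and dense, so its points have full measure. It is a $\mathsf P$-torsor over an open part of the moduli space. Hence $Y^s(F)/\mathsf P(O)\to\cM_L$ is a local homeomorphism. By Fubini, $m$ is locally given by the quotient of a gauge form on $Y$ by one on $\mathsf P$. This quotient generates the determinant of the cotangent complex of $[Y/\mathsf P]$, which is \eqref{eq:det}.
\end{proof}

\subsection{The map $E$}\label{ss:E}

For a function $f$ on $\Bun$ and a half-density $u$ on $\cM_L$, put
\[
Ef=\sum_{V\text{ in the fiber of }\pi}f(V)\,\omega_V^{1/2},
\qquad
\widetilde u(V)=u(V_F)/\omega_V^{1/2}.
\]
Lemma \ref{l:measure} gives
\begin{equation}\label{eq:pairing}
\langle u,Ef\rangle=\int_{\Bun}\widetilde u\,\bar f\,dm
\end{equation}
whenever $u$ and $f$ are non-negative or the integral converges absolutely.

Suppose $\pi$ is injective on a compact open subset of $\Bun^s$. Then $E$ takes the locally constant functions on this subset to a dense space of half-densities on its image. Hence $\bigcup_nE(\cS_n)$ contains a dense subspace of $\cH_L$.

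\subsection{Modifications along the special fiber}\label{ss:langton}

Let $0\to S\to\bar V\to Q\to0$ be an exact sequence of vector bundles on $X_1$. Then $V'=\ker(V\to Q)$ is another model of $V_F$. Its reduction fits into an exact sequence
\[
0\to Q\to\bar V'\to S\to0,
\]
where $Q$ is identified with $\vp V/\vp V'$. The construction is symmetric: $\ker(V'\to S)=\vp V$.

The sheaf $\sEnd V\cap\sEnd V'$ has cokernel $\sHom(S,Q)$ in $\sEnd V$, and cokernel $\sHom(Q,S)$ in $\sEnd V'$. Taking determinants of cohomology, we get $q^{-\chi(\sHom(S,Q))}\omega_V=q^{-\chi(\sHom(Q,S))}\omega_{V'}$. By Riemann-Roch,
\begin{equation}\label{eq:ratio}
\omega_{V'}^{1/2}=q^{-d}\,\omega_V^{1/2},\qquad d=\deg\sHom(S,Q).
\end{equation}

\subsection{Uniformization}\label{ss:unif}

Fix $n$ and a closed point $y\in X_1$. Let $U=X_n\setminus y$, which is affine. Let $\cK$ be the total ring of fractions of the completed local ring $\widehat\cO_y$ of $X_n$.

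Every bundle in $\Bun_n$ is isomorphic over $U$ to $P=\cO^{r-1}\oplus L$, and the isomorphism can be chosen to match a given identification of determinants. Put
\[
\Gamma=SL(P)(U),\qquad G=SL_r(\cK),\qquad G_0=SL_r(\widehat\cO_y).
\]
By gluing \cite{bl}, $\Gamma\backslash G/G_0$ is the groupoid of pairs $(V_n,\ \det V_n\simeq L_n)$. The group $\Gamma$ is discrete in $G$. The group $G$ is unimodular, because it is generated by its compact subgroups.

The pairs with a given underlying bundle $V_n$ have total mass $|O_n^\times|/|\Aut V_n|$. So, for a suitable Haar measure, $\cS_n$ embeds isometrically in $L^p(\Gamma\backslash G)^{G_0}$ for every $p$.

\section{Inflation}\label{s:inflation}

\subsection{}

This section is purely local. We show that a vector with no zero frequency on the last congruence layer is contracted by the Hecke operators, at a rate exponential in the level.

\subsection{}\label{ss:chains}

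Fix $0<i<r$ and $k\geq1$. For $n\geq2$, let $G=SL_r(O_n((t)))$ and $G_0=SL_r(O_n[[t]])$. Consider chains of lattices
\[
O_n[[t]]^r=\Lambda_0\supset\Lambda_1\subset\Lambda_2\supset\dots\subset\Lambda_{2k}
\]
in which each successive quotient is killed by $t$ and is free of rank $i$ over $O_n$. They are the $O_n$-points of a tower $\mathsf{Ch}$ of $2k$ Grassmannian bundles over $O$.

The \emph{endpoint} $\Lambda=\Lambda_{2k}$ is a point of $G/G_0$. Let $\nu$ be its distribution when the chain is chosen uniformly. We have $t^k\Lambda_0\subset\Lambda\subset t^{-k}\Lambda_0$, and therefore
\[
\fsl(\Lambda)\subset t^{-2k}\fsl_r(O_n[[t]]).
\]
Let $N'\subset G$ be the compact subgroup $1+\vp^{n-1}t^{-2k}\fsl_r(O_n[[t]])$.

\begin{thm}\label{t:inflation}
There are $C,\delta>0$, independent of $n$, with the following property. Let $\rho$ be a unitary representation of $G$, and let $v,w$ be $G_0$-fixed vectors. Suppose the average of $v$ under $N'$ is zero. Then
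\[
\Big|\int\langle v,\rho(h)w\rangle\,d\nu(h)\Big|\leq Cq^{-\delta n}\|v\|\,\|w\|.
\]
\end{thm}

\subsection{}

We need a standard sublevel estimate.

\begin{lem}\label{l:sublevel}
Let $\phi\in O[z_1,\dots,z_e]$ have degree at most $b$ in each variable and non-zero reduction modulo $\vp$. For $0<\epsilon\leq1$, the set $\{z\in O^e:|\phi(z)|\leq\epsilon\}$ has volume at most $C\epsilon^{1/be}$, where $C$ depends only on $q,b,e$.
\end{lem}

\begin{proof}
First let $e=1$, and assume only that some coefficient of $\phi$ has absolute value at least $\theta$. If the set has volume greater than $bq^{-j}$, it contains $b+1$ points that are pairwise incongruent modulo $\vp^j$. Lagrange interpolation then gives $\theta\leq\epsilon q^{jb}$. So the volume is at most $bq(\epsilon/\theta)^{1/b}$.

In general, expand $\phi$ in powers of $z_e$ and choose a coefficient $\phi_0(z_1,\dots,z_{e-1})$ with non-zero reduction. By induction, $|\phi_0|>\epsilon^{(e-1)/e}$ outside a set of volume $C\epsilon^{1/be}$. At the remaining points we apply the one-variable bound with $\theta=\epsilon^{(e-1)/e}$.
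\end{proof}

\subsection{Proof of Theorem \ref{t:inflation}}\

\step{1} We pass from the last layer to half the depth. Put $l=\lfloor n/2\rfloor$ and
\[
N=1+\vp^{n-l}t^{-2k}\fsl_r(O_n[[t]]).
\]
This is an abelian subgroup of $G$ containing $N'$. The quotient $N/(N\cap G_0)$ is the finite free $O_l$-module
\[
\mathfrak d=t^{-2k}\fsl_r(O_l[[t]])/\fsl_r(O_l[[t]]),
\]
and the image of $N'$ is $\vp^{l-1}\mathfrak d$.

Fix an additive character $\psi$ of $O_l$ that is non-trivial on $\vp^{l-1}O_l$. The characters of $\mathfrak d$ are the $\psi\circ\eta$, where $\eta:\mathfrak d\to O_l$ is linear. Decompose $v=\sum_\eta v_\eta$ accordingly. The hypothesis says that $v_\eta=0$ unless the reduction $\bar\eta$ of $\eta$ modulo $\vp$ is non-zero.

Let $\Lambda=h\Lambda_0$ be an endpoint. The vector $\rho(h)w$ is fixed by $1+\vp^{n-l}\fsl(\Lambda)\subset N$. So it is orthogonal to $v_\eta$ unless $\eta$ vanishes on $\fsl(\Lambda)$. Therefore
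\[
|\langle v,\rho(h)w\rangle|^2\leq\|w\|^2\sum_{\eta:\ \eta(\fsl(\Lambda))=0}\|v_\eta\|^2.
\]
By Cauchy-Schwarz, it suffices to show that for $\bar\eta\neq0$,
\begin{equation}\label{eq:prob}
\nu\{\Lambda:\eta(\fsl(\Lambda))=0\}\leq Cq^{-\delta l}.
\end{equation}

\step{2} We claim that there is an endpoint $\Lambda$ over $\bar\bF_q$ such that $\bar\eta$ does not vanish on $\fsl(\Lambda)$.

Choose subsets $I,I'\subset\{1,\dots,r\}$ of size $i$ with $1\in I\setminus I'$ and $r\in I'\setminus I$. Multiply the basis vectors indexed by $I$ by $t$, then those indexed by $I'$ by $t^{-1}$, and do this $k$ times. The resulting endpoint $\Lambda$ satisfies $t^{j-2k}E_{r1}\in\fsl(\Lambda)$ for all $j\geq0$, where $E_{ab}$ denotes a matrix unit.

The set of endpoints is stable under $SL_r(\bar\bF_q)$. The conjugates of $E_{r1}$ span $\fsl_r$, in every characteristic. So if the claim were false, $\bar\eta$ would be zero.

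\step{3} The standard charts of the Grassmannians cover $\mathsf{Ch}$ by finitely many affine spaces $\mathbb A^e$ over $O$. Every $O_n$-point lies in one of them. On each chart the endpoint is $h(z)\Lambda_0$ for a fixed matrix $h\in SL_r(O[z_1,\dots,z_e][t^{\pm1}])$. The condition $\eta(\fsl(\Lambda))=0$ becomes the vanishing in $O_l$ of the polynomials
\[
z\mapsto\eta\big(t^jh(z)\,\xi\,h(z)^{-1}\big),\qquad 0\leq j<2k,
\]
where $\xi$ runs over a basis of $\fsl_r$. Their degrees are bounded independently of $\eta$ and $n$.

The special fiber of $\mathsf{Ch}$ is irreducible, so each chart is dense in it. The vanishing of $\bar\eta$ on $\fsl(\Lambda)$ is a closed condition. By Step 2, on each chart one of these polynomials has non-zero reduction. Lifting it to $O$ and applying Lemma \ref{l:sublevel} with $\epsilon=q^{-l}$, we obtain \eqref{eq:prob}. \qed

\section{The compactness theorem}\label{s:main}

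\subsection{}

In this section we define the Hecke operators and state the main theorem precisely. We then deduce it from three lemmas.

\subsection{Hecke operators}\label{ss:hecke}

Fix $x\in X(O)$ and $0<i<r$, and put $L'=L(-ix)$. A prime on $\Bun$, $\cS_n$ or $\cH$ will refer to the determinant $L'$.

Let $V\in\Bun$. For a free quotient $z$ of rank $i$ of the fiber $V|_x$, let $V^z\in\Bun'$ be the kernel of $V\to z$. The quotients $z$ are the $O$-points, or equivalently the $F$-points, of a Grassmannian. Let $d_Vz$ be the probability measure on them that is invariant under $GL(V|_x)$. Put
\[
Tf(V)=\int f(V^z)\,d_Vz.
\]
Similarly, let $T^\dagger f(W)$ be the average of $f(V)$ over the pairs $(V,z)$ with $V^z=W$. Up to twisting by $\cO(x)$, this is the operator $T$ attached to $r-i$.

The bundle $V^z_n$ depends only on $V_n$ and on $z$ modulo $\vp^n$. So $T(\cS'_n)\subset\cS_n$ and $T^\dagger(\cS_n)\subset\cS'_n$. Moreover
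\begin{equation}\label{eq:sym}
\int Tf\cdot f'\,dm=\int f\cdot T^\dagger f'\,dm.
\end{equation}
Indeed, at level $n$ both sides are the same multiple of the integral of $f(W)f'(V)$ over the groupoid of pairs $W_n\subset V_n$. As an equality of measures on the space of pairs, \eqref{eq:sym} extends to all non-negative measurable functions.

Let $\Theta_z$ be the tangent space to the Grassmannian at $z$, and let $\cA=\sEnd V\cap\sEnd V^z$. Then $\sEnd V/\cA=\Theta_z$ and $\sEnd V^z/\cA=\Theta_z^\vee\otimes T_xX$. Hence
\[
\det R\Gamma(\sEnd V^z)\simeq\det R\Gamma(\sEnd V)\otimes(\det\Theta_z)^{-2}\otimes(T_xX)^{i(r-i)}.
\]
Over $F$ this is the isomorphism of \cite{bd}, and it does not depend on the model $V$. Normalize the absolute value on $T_xX_F$ by the lattice $T_xX$, and rescale by the volume of the Grassmannian. We obtain an identification of half-densities at $V^z_F$ with products of a half-density at $V_F$ and a density on the Grassmannian. For \emph{every} model $V$ it satisfies
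\begin{equation}\label{eq:bd}
\omega_{V^z}^{1/2}=\omega_V^{1/2}\cdot d_Vz.
\end{equation}

The Hecke operator $H=H_{x,i}$ is defined by $Hu(V_F)=\int_z u(V^z_F)$. This is the definition of \cite{efk1}, up to a positive constant. By \eqref{eq:sym}, $V_F^z$ is stable for almost all $(V,z)$. We define $H^\dagger$ in the same way from $T^\dagger$.

By \eqref{eq:bd} we have $\widetilde{Hu}=T\widetilde u$. Moreover, $V\mapsto V^z$ is a bijection from the models of $V_F$ to those of $V^z_F$, since the two bundles agree at the generic point of $X_1$. So \eqref{eq:bd} also gives the relations
\begin{equation}\label{eq:HE}
HE=ET,\qquad H^\dagger E=ET^\dagger
\end{equation}
on non-negative functions, cf. \cite{bk2}, \cite{bkpw}.

\subsection{Main result}

Put $\cH=\cH_L$, $\cH_n=E(\cS_n)$ and $\cH_0=0$.

\begin{thm}\label{t:main}\
\begin{enumerate}
\item Each $\cH_n$ is a finite-dimensional subspace of $\cH$, and $\bigcup_n\cH_n$ is dense.
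\item The operator $H$ maps $\cH'_n\ominus\cH'_{n-1}$ to $\cH_n\ominus\cH_{n-1}$, with norm at most $Cq^{-\delta n}$.
\item The operator $H$ extends to a compact operator $\cH'\to\cH$ with adjoint $H^\dagger$. Its $j$th singular value is $O(j^{-\gamma})$ for some $\gamma>0$.
\end{enumerate}
\end{thm}

\subsection{Intermediate results}

Call a bundle on $X_1$ \emph{shallow} if its consecutive Harder-Narasimhan slopes differ by at most $2g-2$. There are finitely many shallow bundles in $\Bun_1$. Let $\cS_n^{sh}\subset\cS_n$ consist of the functions supported where $\bar V$ is shallow.

\begin{lem}\label{l:new}
There is $k\geq1$ such that for each $p\in[2,\infty)$ there are $C,\delta>0$ with the following property. For $n\geq2$, every $f\in\cS_n^{sh}$ is a sum $f^{old}+f^{new}$, with $f^{old}\in\cS_{n-1}^{sh}$ and
\[
\|(TT^\dagger)^kf^{new}\|_p\leq Cq^{-\delta n}\|f\|_p.
\]
\end{lem}

\begin{lem}\label{l:shallow}
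For each $B$ there are $p\in[2,\infty)$ and $C$ with the following property. For every $n\geq1$ and every $f\in\cS_n$ supported on $\Bun^{\leq B}$, there is $f^\flat\in\cS_n^{sh}$ with
\[
Ef^\flat=Ef,\qquad\|f^\flat\|_p\leq C\|f\|_p.
\]
The map $f\mapsto f^\flat$ is linear and defined over $\mathbb Q$.
\end{lem}

\begin{lem}\label{l:L2}
For $f\in\cS_n$, the sum defining $Ef$ converges absolutely almost everywhere, and $Ef\in\cH$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{t:main}]\

\step{1} By Lemmas \ref{l:L2} and \ref{l:shallow}, $\cH_n=E(\cS_n^{sh})$ is a finite-dimensional subspace of $\cH$. Density was noted in \S\ref{ss:E}. This proves (1). A bundle $V_{n-1}$ has at most $|H^1(X_1,\sEnd\bar V)|$ lifts to $X_n$, so we also get $\dim\cH_n\leq C^n$.

\step{2} By \eqref{eq:HE}, $H$ maps $\cH_n'$ to $\cH_n$, and $H^\dagger$ maps $\cH_n$ to $\cH'_n$. Let $u\in\bigcup_n\cH'_n$ and $f\in\bigcup_n\cS_n$. By \eqref{eq:pairing} and \eqref{eq:sym},
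\[
\langle Hu,Ef\rangle=\int T\widetilde u\cdot\bar f\,dm=\int\widetilde u\cdot T^\dagger\bar f\,dm=\langle u,H^\dagger Ef\rangle.
\]
All the integrals converge absolutely, by the same computation for non-negative functions and Lemma \ref{l:L2}. So $H$ and $H^\dagger$ are adjoint on these dense subspaces. In particular, $H$ maps $\cH'_n\ominus\cH'_{n-1}$ to $\cH_n\ominus\cH_{n-1}$. The square of its norm there is the largest eigenvalue $\beta_n$ of $HH^\dagger$ on $\cH_n/\cH_{n-1}$.

\step{3} We now carry out the descent. Take $k$ from Lemma \ref{l:new}. If $V'$ is obtained from $V$ by a chain of $2k$ modifications as in \S\ref{ss:chains}, then $\bar V\subset\bar V'(kx)$. Hence there is $B$, independent of $n$, such that $(TT^\dagger)^k\cS_n^{sh}$ is supported on $\Bun^{\leq B}$. Take $p$ from Lemma \ref{l:shallow} for this $B$. Give $\cH_n/\cH_{n-1}$ the quotient norm coming from $\|\cdot\|_p$ on $\cS_n^{sh}$.

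Let $n\geq2$ and $f\in\cS_n^{sh}$. Modulo $\cH_{n-1}$ we have
\[
(HH^\dagger)^kEf\equiv E(TT^\dagger)^kf^{new}=E\Big(\big((TT^\dagger)^kf^{new}\big)^\flat\Big).
\]
By the two lemmas, the function on the right has norm at most $Cq^{-\delta n}\|f\|_p$. So $(HH^\dagger)^k$ has operator norm at most $Cq^{-\delta n}$ for the quotient norm. Eigenvalues do not depend on the choice of a norm, so $\beta_n^k\leq Cq^{-\delta n}$. This proves (2).

\step{4} Thus $H$ is an orthogonal direct sum of operators of rank at most $C^n$ and norm at most $Cq^{-\delta n}$. This gives (3).
\end{proof}

\subsection{}

We deduce the statement for $PGL_r$.

\begin{proof}[Proof of Corollary \ref{c:pgl}]
The group $\Pic(X)/r$ is finite by the hypothesis on the characteristic. The space $\cH^{ad}$ is the direct sum, over representatives $L$ of this group, of the invariants of the finite group $\Pic(X)[r]$ in $\cH_L$. Twisting by line bundles commutes with $E$ and $T$. So Theorem \ref{t:main} shows that each $H_{x,i}$ is compact on $\cH^{ad}$, with adjoint $H_{x,r-i}$. It also shows that these operators preserve the finite-dimensional subspaces $\cH_n^{ad}$ cut out by the $\cH_n$.

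The Hecke operators commute for formal reasons, cf. \cite{efk1}. At distinct points this is Fubini's theorem. At a single point, a generic chain $V_F\supset V'_F\supset V''_F$ of two modifications is determined by its ends, and $\sEnd V_F\cap\sEnd V''_F\subset\sEnd V'_F$. So the composites in both orders are the integral over the same open Schubert cell, formed with the identification of determinants attached to the pair $(V_F,V''_F)$.

We may therefore diagonalize the operators simultaneously on each $\cH^{ad}_n\ominus\cH^{ad}_{n-1}$. Finally, $H_{x,i}$ on $\cH^{ad}_n$ is a subquotient of the operator $f\mapsto(Tf)^\flat$ on $\bigoplus_L\cS_n^{sh}$. That operator is given by a finite matrix with rational entries, so the eigenvalues are algebraic.
\end{proof}

\section{New functions}\label{s:new}

\subsection{}

In this section we derive Lemma \ref{l:new} from Theorem \ref{t:inflation}.

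\subsection{}

Let $n\geq2$ and $f\in\cS_n^{sh}$. Two lifts of $V_{n-1}$ to $X_n$ differ by a class in $H^1(X_1,\sEnd\bar V)$. They have isomorphic determinants exactly when this class has trace zero in $H^1(X_1,\cO)$, that is, when it comes from $H^1(X_1,\fsl(\bar V))$.

Define $f^{old}(V)$ to be the average of $f$ over the translates of $V_n$ by $H^1(X_1,\fsl(\bar V))$. Then $f^{old}\in\cS_{n-1}^{sh}$. Put $f^{new}=f-f^{old}$.

\subsection{}

Let $\bar x\in X_1$ be the reduction of $x$. Choose $k\geq1$ such that $H^1(X_1,\fsl(\bar V)(2k\bar x))=0$ for all shallow $\bar V\in\Bun_1$.

Apply \S\ref{ss:unif} with $y=\bar x$, using a local equation $t$ for $x$. Then $G$ and $G_0$ are the groups of \S\ref{ss:chains}. Let $\rho$ be the right regular representation of $G$ on $L^2(\Gamma\backslash G)$.

Right translation by $1+\vp^{n-1}\xi\in N'$ changes $V_n$ by the class in $H^1(X_1,\fsl(\bar V))$ of the polar part of $\xi$. By the choice of $k$, this homomorphism from $N'$ to $H^1(X_1,\fsl(\bar V))$ is surjective when $\bar V$ is shallow. So $f^{old}$ is the average of $f$ under $N'$. It follows that $f^{new}$ has average zero under $N'$, and that $\|f^{new}\|_p\leq2\|f\|_p$ for all $p$.

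\subsection{}

On $\cS_n$, the operator $(TT^\dagger)^k$ is symmetric and equals $\int\rho(h)\,d\nu(h)$. So for $f'\in\cS_n$,
\[
\langle(TT^\dagger)^kf^{new},f'\rangle=\int\langle f^{new},\rho(h)f'\rangle\,d\nu(h).
\]
By Theorem \ref{t:inflation}, the linear map $f\mapsto(TT^\dagger)^kf^{new}$ on $\cS_n^{sh}$ has norm at most $Cq^{-\delta n}$ for $\|\cdot\|_2$. It has norm at most $2$ for $\|\cdot\|_\infty$, because $T$ and $T^\dagger$ are averages. The Riesz-Thorin theorem now gives Lemma \ref{l:new}. \qed

\section{Unstable bundles}\label{s:unstable}

\subsection{}

In this section we prove Lemma \ref{l:shallow}. The argument is close in spirit to the boundedness theorem of \cite{bkp2}. The additional points are that the level does not grow, and that the estimate is uniform in the level.

\subsection{The transport operator}

Let $\Pi$ be a Harder-Narasimhan polygon that is not shallow. Fix a vertex of $\Pi$, at rank $a$, where the slope drops by more than $2g-2$. Let $\Bun^\Pi$ be the set of $V$ such that $\bar V$ has polygon $\Pi$. Let $\cS_n^\Pi\subset\cS_n$ be the finite-dimensional space of functions supported on it.

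For $V\in\Bun^\Pi$, let $S\subset\bar V$ be the Harder-Narasimhan piece of rank $a$, and let $Q=\bar V/S$. The integer $d=\deg\sHom(S,Q)$ is negative and depends only on $\Pi$ and $a$. Since $\mu_{\min}(S)-\mu_{\max}(Q)>2g-2$, Serre duality gives
\begin{equation}\label{eq:vanish}
H^1(X_1,\sHom(Q,S))=0.
\end{equation}

Conversely, let $W\in\Bun$. Call a subbundle $Q\subset\bar W$ \emph{admissible} if the polygons of $S=\bar W/Q$ and of $Q$ are the parts of $\Pi$ before and after the chosen vertex. In that case
\[
W_Q=\vp^{-1}\ker(W\to S)
\]
lies in $\Bun^\Pi$, and $S$ is the Harder-Narasimhan piece of rank $a$ of its reduction.

By \S\ref{ss:langton}, the map $(W,Q)\mapsto W_Q$ is a bijection between admissible pairs and models with polygon $\Pi$, for any given generic fiber. For $f\in\cS_n^\Pi$, define
\[
\tau f(W)=q^{d}\sum_{Q\text{ admissible}}f(W_Q).
\]
By \eqref{eq:ratio} we have $\omega_{W_Q}^{1/2}=q^{d}\omega_W^{1/2}$. Hence
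\begin{equation}\label{eq:tau}
E\tau f=Ef,\qquad\|\tau f\|_1\leq q^{|d|}\|f\|_1,
\end{equation}
where the second statement follows from Lemma \ref{l:measure}.

The polygon of an extension lies on or below that of the direct sum. So $\tau f$ is supported on polygons $\leq\Pi$. Only finitely many $\bar W$ occur, and each has finitely many admissible $Q$. Hence $\|\tau f\|_\infty\leq C\|f\|_\infty$.

\begin{lem}\label{l:level}
For $n\geq 1$ we have $\tau(\cS_n^\Pi)\subset\cS_n$.
\end{lem}

\begin{proof}
Suppose we are given an isomorphism $W_n\simeq W'_n$, carrying an admissible $Q$ to $Q'$. We show that $V=W_Q$ and $V'=W'_{Q'}$ are isomorphic modulo $\vp^n$.

Cover the $\vp$-adic completion of $X$ by two affine opens, and lift the given isomorphism to isomorphisms $\phi_1,\phi_2$ over them. Each $\phi_j$ carries $V$ to $V'$. On the overlap, $\phi_2^{-1}\phi_1=1+\vp^n\xi$ with $\xi$ a section of $\sEnd W$.

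Since $\vp V\subset W\subset V$, the endomorphism $\vp\xi$ maps $V$ into $W$ and $W$ into $\vp V$. So it preserves $V$, and its reduction is a section of $\sHom(Q,S)\subset\sEnd\bar V$. By \eqref{eq:vanish}, this section equals $\xi_1-\xi_2$, where $\xi_j$ is a section of $\sHom(Q,S)$ on the $j$th open. Any product of two sections of $\sHom(Q,S)\subset\sEnd\bar V$ is zero. Therefore the isomorphisms $\phi_j\circ(1-\vp^{n-1}\xi_j)$ from $V_n$ to $V'_n$ agree on the overlap.
\end{proof}

\subsection{The part that stays in the stratum}

Let $Zf$ be the restriction of $\tau f$ to $\Bun^\Pi$. Then $Z$ is an endomorphism of $\cS_n^\Pi$.

\begin{lem}\label{l:Z}
We have $\|Zf\|_\infty\leq q^{-1}\|f\|_\infty$.
\end{lem}

\begin{proof}
Let $W\in\Bun^\Pi$, and let $S'\subset\bar W$ be the Harder-Narasimhan piece of rank $a$. Suppose $Q$ is admissible, with quotient $S$, and let $b$ be the rank of $S'\cap Q$. Considering the kernel and image of $S'\to S$, we get
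\[
\deg S'\leq b\,\mu_{\max}(Q)+\deg S-b\,\mu_{\min}(S).
\]
As $\deg S'=\deg S$, it follows that $b=0$, and then that $S'\to S$ is an isomorphism.

So every admissible $Q$ is a complement to $S'$. The complements form a torsor under $\Hom(\bar W/S',S')$. By \eqref{eq:vanish} and Riemann-Roch, this group has $q^{-d-a(r-a)(g-1)}$ elements. After multiplying by $q^d$, we obtain the bound $q^{-a(r-a)(g-1)}\leq q^{-1}$.
\end{proof}

\subsection{Proof of Lemma \ref{l:shallow}}

Finitely many polygons occur on $\Bun^{\leq B}$. Choose $p\geq2$ larger than $1+|d|$ for each of those that are not shallow.

Let $\Pi$ be one of these. By \eqref{eq:tau}, Lemma \ref{l:Z} and the Riesz-Thorin theorem, the norm of $Z$ for $\|\cdot\|_p$ is at most
\[
q^{|d|/p}\,q^{-(1-1/p)}<1.
\]
In the same way, the norm of $\tau$ is bounded independently of $n$.

For $f\in\cS_n^\Pi$, put $f_1=(1-Z)^{-1}f$. Then
\[
Ef=Ef_1-EZf_1=E(\tau-Z)f_1.
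\]
The function $(\tau-Z)f_1$ lies in $\cS_n$ by Lemma \ref{l:level}. It is supported on polygons strictly below $\Pi$, hence on $\Bun^{\leq B}$, and its norm is at most $C\|f\|_p$. It depends on $f$ through a matrix with rational entries. Induction on the polygon completes the proof. \qed

\section{Square integrability}\label{s:L2}

\subsection{}

In this section we prove Lemma \ref{l:L2}. The proof does not use the other two lemmas.

Any $f\in\cS_n$ is dominated by a multiple of the characteristic function of some $\Bun^{\leq B}$. So we may assume that $f$ is this characteristic function, which has level $1$.

Up to scaling, each model of $V_F$ has a unique representative $V'\subset V$ with $V'\not\subset\vp V$. We call such a $(V,V')$ a \emph{pair}. By \eqref{eq:pairing},
\begin{equation}\label{eq:norm}
\|Ef\|^2=\int_{\Bun^{\leq B}}\ \sum_{\substack{(V,V')\text{ a pair}\\ V'\in\Bun^{\leq B}}}(\omega_{V'}/\omega_V)^{1/2}\,dm(V).
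\end{equation}
The terms with $V'=V$ contribute $m(\Bun^{\leq B})<\infty$, and we discard them.

\subsection{Paths}

The \emph{length} of a pair is the least $\ell\geq1$ with $\vp^\ell V\subset V'$. Define models
\[
V^j=V\cap\vp^{j-\ell}V',\qquad 0\leq j\leq\ell.
\]
Then $V^0=V$, $V^\ell=V'$ and $\vp V^j\subset V^{j+1}\subset V^j$. For $0\leq j<\ell$, put
\[
S_j=V^{j+1}/\vp V^j,\qquad Q_j=V^j/V^{j+1},\qquad d_j=\deg\sHom(S_j,Q_j).
\]
The $S_j$ and $Q_j$ are non-zero vector bundles on $X_1$, and $V^{j+1}$ is the modification of $V^j$ described in \S\ref{ss:langton}. By \eqref{eq:ratio}, the summand in \eqref{eq:norm} is
\[
\wt(V,V')=\prod_{j=0}^{\ell-1}q^{-d_j}.
\]

For $0<j<\ell$ we have $V^{j+1}\cap\vp V^{j-1}=\vp V^j$. This says that the subbundles $S_j$ and $Q_{j-1}$ of $\bar V^j$ have zero intersection. So there are injections
\[
S_{\ell-1}\hookrightarrow\dots\hookrightarrow S_0\subset\bar V,\qquad
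Q_0\hookrightarrow\dots\hookrightarrow Q_{\ell-1}\subset\bar V'.
\]
Call $j$ a \emph{break} if $S_j\to S_{j-1}$ is not an isomorphism. Thus $j$ is not a break exactly when $S_j$ is a complement to $Q_{j-1}$ in $\bar V^j$. In that case $d_j=d_{j-1}$.

Call a pair \emph{good} if $\mu_{\max}(\bar V)\leq B$ and $\mu_{\max}(Q_{\ell-1})\leq B$. All the pairs in \eqref{eq:norm} are good.

For a good pair, all the $S_j$, $Q_j$ and $\bar V^j$ have $\mu_{\max}\leq B$. Since $\deg S_j+\deg Q_j=\deg\bar V$ is fixed, these bundles lie in a finite set depending only on $B$. At a break, either the rank of $S_j$ drops, or its rank is unchanged and its degree drops. Hence a good pair has at most $c$ breaks, where $c$ depends only on $B$.

\subsection{}

For $\sigma\subset\{1,\dots,\ell-1\}$, let $\sum_{\ell,\sigma}$ denote the sum over the good pairs $(V,V')$ of length $\ell$ whose set of breaks is $\sigma$, with $V$ fixed. Put
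\[
I(\ell,\sigma)=\int\sum\nolimits_{\ell,\sigma}\wt(V,V')\,dm(V).
\]
Clearly $I(1,\emptyset)<\infty$.

For a pair of length $\ell$, write $S=S_{\ell-1}$ and $Q=Q_{\ell-1}$. Let $e(V,V')\in\Ext^1(S,Q)$ be the class of the extension $0\to Q\to\bar V'\to S\to0$. The next lemma says that this class is equidistributed.

\begin{lem}\label{l:equi}
We have
\[
\int\sum\nolimits_{\ell,\sigma}\wt\cdot|\Hom(S,Q)|\cdot\mathbf 1_{e=0}\ dm
=\int\sum\nolimits_{\ell,\sigma}\wt\cdot\frac{|\Hom(S,Q)|}{|\Ext^1(S,Q)|}\ dm.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:L2}, assuming Lemma \ref{l:equi}]
A good pair of length $\ell+1$ is determined by its truncation $(V,V^\ell)$ and the subbundle $S_\ell\subset\bar V^\ell$. The truncation is a good pair of length $\ell$, with the same $V^j$ for $j\leq\ell$. There are boundedly many choices for $S_\ell$, and $d_\ell$ is bounded. So
\[
I(\ell+1,\sigma\cup\{\ell\})\leq C\cdot I(\ell,\sigma).
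\]

If $\ell$ is not a break, then $S_\ell$ is a splitting of the extension $e(V,V^\ell)$. There are $|\Hom(S,Q)|\cdot\mathbf 1_{e=0}$ splittings, and each multiplies the weight by $q^{-d}$, where $d=\deg\sHom(S,Q)$. If $S$ has rank $a$, Riemann-Roch gives
\[
q^{-d}\,\frac{|\Hom(S,Q)|}{|\Ext^1(S,Q)|}=q^{-a(r-a)(g-1)}\leq q^{-1}.
\]
Lemma \ref{l:equi}, whose proof applies equally with the extra factor $q^{-d}$, therefore gives
\[
I(\ell+1,\sigma)\leq q^{-1}I(\ell,\sigma).
\]

Since $|\sigma|\leq c$, we get $I(\ell,\sigma)\leq Cq^{-\ell}$. There are at most $\ell^c$ possible sets $\sigma$ for a given $\ell$. Hence \eqref{eq:norm} is finite.
\end{proof}

\subsection{Proof of Lemma \ref{l:equi}}

We show that the identity holds with $\wt\cdot|\Hom(S,Q)|$ replaced by any non-negative function of the $\bar V^j$, $S_j$, $Q_j$ for $j<\ell$.

\step{1} Everything in the statement depends only on $V_n$, for $n=\ell+1$, and on the image of $V'$ in $V_n$. We use \S\ref{ss:unif} at this level, for any closed point $y$. Let $R$ be the local ring of $X_n$ at its generic point, and identify the generic fiber of $P$ with $R^r$.

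For the bundle attached to $h\in G$, the pairs of length $\ell$ correspond to the submodules $\fm\subset R^r$ with $\fm\not\subset\vp R^r$ for which $\ell$ is the least integer such that $\vp^\ell R^r\subset\fm$. This set of submodules does not depend on $h$, and $\Gamma$ acts on it. Unfolding, each side of the identity becomes a sum over $\Gamma$-orbits of integrals over $\Gamma_\fm\backslash G$, where $\Gamma_\fm$ is the stabilizer of $\fm$. We compare these one at a time.

Fix $\fm$, and put $\fm_j=\{v\in R^r:\vp^{\ell-j}v\in\fm\}$. Choose a basis $e_1,\dots,e_r$ of $R^r$ with $\fm=\bigoplus_b\vp^{\lambda_b}Re_b$. Then
\[
\fm_j=\bigoplus_b\vp^{\max(0,\,\lambda_b+j-\ell)}Re_b.
\]
The generic fiber of $\bar V^j$ is $\fm_j/\vp\fm_j$. That of $S$ has a basis indexed by the $b$ with $\lambda_b=0$, and that of $Q$ has a basis indexed by the remaining $b$.

\step{2} Let $\fn\subset\End(R^r)$ consist of the $\xi$ such that $\xi\fm_j\subset\vp\fm_j$ for all $0\leq j<\ell$. It is a nilpotent algebra of the form $\bigoplus\vp^{n_{ab}}RE_{ab}$, with $n_{ab}\geq1$ and $n_{aa}=1$. Put
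\[
\mathsf N=\{1+\xi:\ \xi\in\fn\otimes_R\cK,\ \det(1+\xi)=1\}\subset G.
\]
This closed nilpotent subgroup stabilizes $\fm\otimes_R\cK$ and is normalized by $\Gamma_\fm$.

We claim that $\Gamma\cap\mathsf N$ is cocompact in $\mathsf N$. Filter $\mathsf N$ by congruence modulo powers of $\vp$. Each graded piece is a vector space over the local field $\cK/\vp\cK$, and is spanned by the images of root subgroups and coroot subgroups. Choose a non-nilpotent $\phi\in\cO(U)$ such that all the $\phi E_{ab}$ preserve $P$. For $\alpha\in\cO(U)$, the group $\Gamma\cap\mathsf N$ contains the elements $1+\vp^j\phi\alpha E_{ab}$ with $a\neq b$ and $j\geq n_{ab}$. It also contains the values of the coroots at $1+\vp^j\phi\alpha$ for $j\geq1$. These give a cocompact subgroup of each graded piece, which proves the claim.

It follows that $\Gamma_\fm\mathsf N$ is closed and unimodular. So in an integral over $\Gamma_\fm\backslash G$, we may replace the integrand $\Phi(h)$ by the average of $\Phi(uh)$ over $u\in(\Gamma\cap\mathsf N)\backslash\mathsf N$.

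\step{3} We determine the effect of replacing $h$ by $uh$, for $u=1+\xi\in\mathsf N$. Nothing changes over $U$. At $y$, each lattice $V^j$ is replaced by its image under $u$.

For $j<\ell$, the element $u$ acts trivially on $(\fm_j/\vp\fm_j)\otimes\cK$. So the $\bar V^j$, $S_j$ and $Q_j$ with $j<\ell$ are unchanged. In particular the weight, the breaks, and the property of being good are unchanged.

For $j=\ell$, the endomorphism $\xi$ maps $\fm$ into $\vp\fm_{\ell-1}$, and maps $\vp\fm_{\ell-1}$ into $\vp\fm$. So $u$ acts on $(\fm/\vp\fm)\otimes\cK$ by $1+\bar\xi$, where $\bar\xi$ is a section of $\sHom(S,Q)$ on the punctured formal disc at $y$. The class $e$ is translated by the \v Cech class of $\bar\xi$ in $H^1(X_1,\sHom(S,Q))=\Ext^1(S,Q)$.

\step{4} We have obtained a continuous homomorphism from $\mathsf N$ to the finite group $\Ext^1(S,Q)$. It is trivial on $\Gamma\cap\mathsf N$, because there $\bar\xi$ is regular on $U$.

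It is also surjective. Indeed, suppose $\lambda_a=0$ and $\lambda_b>0$. For $j<\ell$ we have $\max(0,\lambda_b+j-\ell)\leq\lambda_b-1$. So $1+\vp^{\lambda_b}\alpha E_{ba}$ lies in $\mathsf N$ for every $\alpha\in\cK$. Products of these elements give every section of $\sHom(S,Q)$ on the punctured disc. As $U$ is affine, such sections represent every class in $H^1$.

Hence the average of $\mathbf 1_{e=0}$ over $(\Gamma\cap\mathsf N)\backslash\mathsf N$ is $|\Ext^1(S,Q)|^{-1}$, while the other factors of the integrand are constant. This proves the lemma. \qed

\end{document}
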